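\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Square classes and Heilbronn's theorem with exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J54, 11L40, 11B25}
\keywords{Diophantine inequalities, Heilbronn's theorem, quadratic
residues, character sums}

\begin{document}

\begin{abstract}
We show that $\min_{1\leq n\leq N}\|\xi n^2\|\leq N^{-2/3+o(1)}$
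uniformly in the real number $\xi$. This improves the exponent $4/7$
obtained by Zaharescu in 1995, and it uses the recent zero-free
half-plane for Dirichlet $L$-functions. Without that input we obtain
the exponent $26/45$, which also exceeds $4/7$, by proving with
classical tools that every coset of the squares modulo an arbitrary
integer $q$ has a positive representative $\ll q^{3/13+\eps}$. As an
application we improve a bound of Dietmann and Elsholtz for
two-dimensional progressions that avoid the squares.
\end{abstract}

\maketitle

\section{Introduction}

Let $\|\cdot\|$ be the distance to the nearest integer. Dirichlet's
theorem provides, for all reals $\xi$ and $N\geq1$, a positive integer
$n\leq N$ with $\|\xi n\|<1/N$. The corresponding problem for squares
is to determine the order of
\[\M(N)=\sup_{\xi\in\R}\ \min_{1\leq n\leq N}\|\xi n^2\|.\]
It was raised by Hardy and Littlewood \cite{HL} in 1914, and one
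expects that $\M(N)\ll_\eps N^{-1+\eps}$. Vinogradov \cite{Vin} proved
such a bound with exponent $2/5$ in place of $1$, and Heilbronn
\cite{Hei} reached $1/2$, which corresponds to square root
cancellation in the Weyl sums involved. Baker's book \cite{Bak} covers
this theory. The exponent $1/2$ was passed in the following

\begin{thm}[Zaharescu \cite{Zah}]\label{thm:Z}
Let $\eps>0$.
\begin{enumerate}
\item We have $\M(N)\ll_\eps N^{-4/7+\eps}$.
\item For each $\xi\in\R$ there are infinitely many $n\in\N$ with
$\|\xi n^2\|<n^{-2/3+\eps}$.
\end{enumerate}
\end{thm}

The second assertion does not say where the solutions lie. To our
knowledge the first has remained the best unconditional bound for
$\M(N)$.

A related question, due to Croot, Lyall and Rice \cite{CLR}, asks how
large a progression
\begin{equation}\label{eq:P}
\mathcal P=\{x_1q_1+x_2q_2\colon x_i\in\Z,\ |x_i|\leq X_i\},
\qquad q_1,q_2\in\N,
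\end{equation}
can be if it contains no non-zero square. Their estimate was recently
sharpened.

\begin{thm}[Dietmann and Elsholtz \cite{DE}]\label{thm:DE}
If $\mathcal P\subset[-T,T]$ is proper and contains no non-zero
square, then $|\mathcal P|\ll_\eps T^{20/27+\eps}$.
\end{thm}

Both problems are tied to the size of quadratic non-residues, and
hence to the zeros of $L$-functions. On the latter subject the
following theorem appeared as a preprint in 2026; see also
\cite{OAI2,Liu}.

\begin{thm}[OpenAI {\cite[Theorem 1.1]{OAI}}]\label{thm:QRH}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with
$\Re s>7/8$.
\end{thm}

Our purpose is to close the gap between the two parts of Theorem
\ref{thm:Z}, and to show that the first part can be improved even
without Theorem \ref{thm:QRH}. The results are formulated in Section
\ref{sec:results}. Section \ref{sec:transfer} reduces them to a
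problem on cosets of the squares, which is treated in Section
\ref{sec:halfplane} by means of Theorem \ref{thm:QRH}. Section
\ref{sec:sums} contains character sum estimates, and Section
\ref{sec:classical} uses them for an independent treatment of the same
problem. Progressions are the subject of Section \ref{sec:prog}.

\section{Square classes and statement of results}\label{sec:results}

Our main result gives the exponent $2/3$ at every scale and uniformly
in $\xi$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for all $\xi\in\R$ and all
$N\geq3$
\[\min_{1\leq n\leq N}\|\xi n^2\|\leq N^{-\frac23+\frac C{\log\log N}}.\]
\end{thm}

The proof quotes Theorem \ref{thm:QRH}, which we have not verified
ourselves. We therefore also prove the following weaker bound from
classical results alone. Note that $\frac{26}{45}=\frac47+\frac2{315}$.

\begin{thm}\label{thm:classical}
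Independently of Theorem \ref{thm:QRH}, for all $\eps>0$, $\xi\in\R$
and $N\geq1$
\[\min_{1\leq n\leq N}\|\xi n^2\|\ll_\eps N^{-\frac{26}{45}+\eps}.\]
\end{thm}

Both theorems come from estimates for the following quantity.

\begin{defi}
For $q\in\N$ let $G(q)$ be the quotient of $(\Z/q\Z)^\times$ by its
subgroup of squares. We call its elements square classes, and we write
$[n]_q$ for the class of an integer $n$ coprime to $q$. Let $D(q)$ be
the least $D\in\N$ such that every square class contains an integer
in $[1,D]$.
\end{defi}

Bounding $D(q)$ amounts to finding a small integer with prescribed
Legendre symbols, a problem studied for typical $q$ by Hanson, Vaughan
and Zhang \cite{HVZ}. Burgess's inequality \cite{Bur2} gives
$D(q)\ll_\eps q^{1/4+\eps}$. For prime $q$ there is just one character
to consider, and a device of Vinogradov lowers the exponent to
$1/(4\sqrt e)$, see \cite{Bur1}. For composite $q$ an unbounded number
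of characters must be controlled at once. We show that one can still
go below $1/4$.

\begin{thm}\label{thm:classes}
Independently of Theorem \ref{thm:QRH}, we have
$D(q)\ll_\eps q^{3/13+\eps}$ for all $q\in\N$ and $\eps>0$.
\end{thm}

Finally we improve Theorem \ref{thm:DE}. The progression need not be
proper.

\begin{cor}\label{cor:prog}
Let $T\geq1$, and let $\mathcal P\subset[-T,T]$ be a progression
\eqref{eq:P} without non-zero squares. Then
$|\mathcal P|\ll_\eps T^{2/3+\eps}$. The bound
$|\mathcal P|\ll_\eps T^{32/45+\eps}$ holds independently of Theorem
\ref{thm:QRH}.
\end{cor}

\begin{rem}
The idea of making the problem linear by a modular square root, after
multiplication by a small integer, is to be credited to Zaharescu
\cite{Zah}. Section \ref{sec:transfer} is a self-contained version of
this reduction, and we claim no novelty for its method. Given that
section and Theorem \ref{thm:QRH}, the deduction of Theorem
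\ref{thm:main} is short, and it is the one that would be made under
the generalized Riemann hypothesis. The main new argument is the proof
of Theorem \ref{thm:classes}.
\end{rem}

We fix some notation. As usual $\tau(q)$ and $\omega(q)$ count the
divisors and the distinct prime divisors of $q$. We freely use the
bounds
\[|G(q)|\leq2^{\omega(q)+1},\qquad \tau(q)=q^{o(1)},\qquad
\omega(q)\ll\frac{\log q}{\log\log q},\qquad
\frac{\varphi(q)}q\gg\frac1{\log\log q},\]
the last two for $q\geq3$. Put $S(x,\chi)=\sum_{1\leq n\leq x}\chi(n)$.
The characters of $G(q)$ are the real Dirichlet characters modulo $q$.
Thus for $(a,q)=1$
\begin{equation}\label{eq:orth}
\#\{1\leq n\leq x\colon (n,q)=1,\ [n]_q=[a]_q\}
=\frac1{|G(q)|}\sum_{\chi\text{ real}}\chi(a)S(x,\chi).
\end{equation}
If $\chi$ modulo $q$ is induced by the primitive character $\chi^*$,
then
\begin{equation}\label{eq:mob}
S(x,\chi)=\sum_{e\mid q}\mu(e)\chi^*(e)S(x/e,\chi^*).
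\end{equation}
In particular, the number $\Phi_q(x)$ of positive integers up to $x$
that are coprime to $q$ satisfies
\begin{equation}\label{eq:Phi}
\Bigl|\Phi_q(x)-\frac{\varphi(q)}qx\Bigr|\leq2^{\omega(q)}\leq\tau(q).
\end{equation}

\section{Small representatives give small fractional parts}
\label{sec:transfer}

We begin with the passage from a rational approximation of $\xi$ to a
small value of $\|\xi n^2\|$.

\begin{lem}\label{lem:linear}
Let $\xi\in\R$, $N\geq1$ and $0<\delta\leq1$. Suppose that $q\in\N$
and $a\in\Z$ are coprime and that
\begin{equation}\label{eq:box}
D(q)\,q\leq\delta N^2\quad\text{and}\quad D(q)\,|q\xi-a|\leq\delta^2.
\end{equation}
Then $\|\xi n^2\|\leq2\delta$ for some integer $1\leq n\leq N$.
\end{lem}

\begin{proof}
Choose $1\leq d\leq D(q)$ in the square class of $a$, so that
$a\equiv db^2\pmod q$ for some $b\in\Z$. Put $R=(dq/\delta)^{1/2}$.
Then $1\leq R\leq N$. Dirichlet's theorem for $b/q$ gives integers $n$
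and $t$ with
\[1\leq n\leq R,\qquad |t|\leq q/R,\qquad bn\equiv t\pmod q.\]
Hence $an^2\equiv dt^2\pmod q$, and
\[\|\xi n^2\|\leq\frac{dt^2}q+\frac{|q\xi-a|}qn^2
\leq\frac{dq}{R^2}+\frac{d\,|q\xi-a|}\delta\leq2\delta.\qedhere\]
\end{proof}

When $D(q)$ is very small, a single approximation of $\xi$ is enough.

\begin{prop}\label{prop:simple}
Let $N\geq1$ and $D=\max_{q\leq N^{4/3}}D(q)$. Then
$\M(N)\leq2(D/N)^{2/3}$.
\end{prop}

\begin{proof}
We may assume that $\delta=(D/N)^{2/3}$ is at most $1$. Then
$K=D\delta^{-2}$ lies in $[1,N^{4/3}]$, and $DK=\delta N^2$. Given
$\xi$, there are coprime $a,q$ with $1\leq q\leq K$ and
$|q\xi-a|\leq1/K$. They satisfy \eqref{eq:box}.
\end{proof}

If $D(q)$ is only bounded by a power of $q$, this argument is
wasteful, because there may be many denominators to choose from. The
next lemma finds a good one. Its proof follows Linnik's use of the
large sieve for the least non-residue \cite{Lin}. We need the
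inequality
\begin{equation}\label{eq:LS}
\sum_{f\leq Q}\ \sum_{\substack{\chi\bmod f\\\text{primitive}}}
\Bigl|\sum_{m\leq M}c_m\chi(m)\Bigr|^2
\ll(Q^2+M)\sum_{m\leq M}|c_m|^2,
\end{equation}
valid for arbitrary complex $c_m$, see \cite[Theorem 7.13]{IK}.

\begin{lem}\label{lem:linnik}
Let $0<\lambda\leq1$, let $Q$ be sufficiently large in terms of
$\lambda$, and put $x=Q^\lambda$. If $q\geq1$ and $q'\geq0$ are
coprime integers with $q'+xq\leq Q$, then $D(q'+jq)\leq x$ for some
integer $1\leq j\leq x$.
\end{lem}

\begin{proof}
Put $k=\lceil2/\lambda\rceil$ and $W=x^{1/(4k+4)}$. Call a primitive
character $\chi$ of conductor $1<f\leq Q$ bad if
\[|S(x/e,\chi)|>x/W\]
for some $e\in\N$. The trivial bounds for this sum show that then
$e<W$ and $f>x/W$.

For fixed $e$ we have $S(x/e,\chi)^k=\sum_{m\leq x^k}c_m\chi(m)$,
where the coefficients do not depend on $\chi$ and
$0\leq c_m\leq\tau(m)^k$. Since $x^k\geq Q^2$, inequality
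\eqref{eq:LS} bounds the sum of $|S(x/e,\chi)|^{2k}$ over our
characters by $x^{2k}Q^{o(1)}$. Summing over $e<W$, we see that at
most $W^{2k+1}Q^{o(1)}$ characters are bad.

If a bad conductor $f$ divides some $q'+jq$, then $(f,q)=1$. So it
divides $q'+jq$ for at most $x/f+1\leq2W$ values $1\leq j\leq x$.
Altogether this concerns at most $W^{2k+2}Q^{o(1)}=x^{1/2}Q^{o(1)}$
values of $j$. We can therefore choose $j$ such that no bad conductor
divides $r=q'+jq$. By \eqref{eq:mob}, every non-principal $\chi$
modulo $r$ satisfies $|S(x,\chi)|\leq\tau(r)x/W$. By \eqref{eq:orth}
and \eqref{eq:Phi}, each square class modulo $r$ now contains at least
\[\frac{\Phi_r(x)}{|G(r)|}-\frac{\tau(r)x}W
\geq xQ^{-o(1)}-\frac{xQ^{o(1)}}W>0\]
integers in $[1,x]$.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $0<\kappa\leq1$ and suppose that $D(q)\leq Bq^\kappa$ for all
$q\in\N$. Then
\[\M(N)\ll_{B,\kappa,\eta}N^{-\eta}\qquad\text{for every }
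0<\eta<\frac2{3+2\kappa}.\]
\end{prop}

\begin{proof}
Let $\xi\in\R$, and let $N$ be large in terms of $B$, $\kappa$ and
$\eta$. Put
\[\delta=N^{-\eta},\qquad \beta=2-(3+2\kappa)\eta>0,\qquad
A=\delta^3N^2=N^\beta\delta^{-2\kappa},\qquad x=N^{\beta/10}.\]
The vectors
\[v(q,a)=\Bigl(\frac q{\delta N^2},\frac{q\xi-a}{\delta^2}\Bigr),
\qquad(q,a)\in\Z^2,\]
form a lattice of determinant $1/A$. By Lemma \ref{lem:linear} it
suffices to find a coprime pair with $q\geq1$ and
$D(q)|v(q,a)|\leq1$, where $|\cdot|$ is the Euclidean norm.

Take a reduced basis $u=v(q,a)$, $u'=v(q',a')$, with signs chosen so
that $q,q'\geq0$. Then
\[|u|\leq|u'|,\qquad|u|\,|u'|\leq2/A,\qquad qa'-q'a=\pm1.\]
In particular $|u|<1$, which forces $q\geq1$. There are two cases.

\emph{Case 1: $|u'|>1/(2x^2)$.} Here $|u|\leq4x^2/A$, so
$q\leq\delta N^2|u|\leq4x^2\delta^{-2}$. Consequently
\[D(q)|u|\leq16Bx^4\delta^{-2\kappa}A^{-1}=16Bx^4N^{-\beta}\leq1,\]
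and the pair $(q,a)$ will do.

\emph{Case 2: $|u'|\leq1/(2x^2)$.} Here $|u'|+x|u|\leq1/x$, and so
$q'+xq\leq N^2$. Lemma \ref{lem:linnik} with $Q=N^2$ gives
$1\leq j\leq x$ with $D(q'+jq)\leq x$. The pair $(q'+jq,a'+ja)$ is
coprime, and its vector $u'+ju$ has norm at most $1/x$. So this pair
will do.
\end{proof}

With Burgess's value $\kappa=\frac14+\eps$ we recover the first part
of Theorem \ref{thm:Z}.

\section{The case of a zero-free half-plane}\label{sec:halfplane}

Theorem \ref{thm:QRH} enters the paper only through the following
standard consequence.

\begin{prop}\label{prop:QRH}
For all $q\in\N$ we have $D(q)\ll2^{8\omega(q)}(\log2q)^{16}$.
\end{prop}

\begin{proof}
Let $x\geq2$, let $\chi$ be a real character modulo $q$, and let
$1_\chi$ be $1$ if $\chi$ is principal and $0$ otherwise. The explicit
formula, truncated at height $x$, reads
\[\sum_{n\leq x}\Lambda(n)\chi(n)=1_\chi x
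-\sum_{|\Im\varrho|\leq x}\frac{x^\varrho-1}\varrho+O(\log^2(qx)),\]
where $\varrho$ runs through the non-trivial zeros of $L(s,\chi^*)$.
There are $O(\log(q(|t|+2)))$ such zeros with $|\Im\varrho-t|\leq1$
(see \cite[Chapter 5]{IK} for both facts). Theorem \ref{thm:QRH} and
the functional equation give $\frac18\leq\Re\varrho\leq\frac78$. Hence
the sum over the zeros is $O(x^{7/8}\log^2(qx))$. By orthogonality,
for every $g\in G(q)$,
\[\sum_{\substack{n\leq x,\ (n,q)=1\\ [n]_q=g}}\Lambda(n)
=\frac x{|G(q)|}+O\bigl(x^{7/8}\log^2(qx)\bigr).\]
Take $x=(C_02^{\omega(q)}\log^22q)^8$ with $C_0\geq3$. Then
$\log(qx)\ll\log C_0\,\log2q$, so the right-hand side is positive once
the absolute constant $C_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $N\geq3$ and $q\leq N^{4/3}$, Proposition \ref{prop:QRH} gives
$\log D(q)\ll\log N/\log\log N$. Now apply Proposition
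\ref{prop:simple}.
\end{proof}

\begin{rem}
The value $7/8$ affects only the constant $C$. Any fixed half-plane
$\Re s>\sigma$ with $\sigma<1$ that is zero-free for $\zeta(s)$ and
for all real characters would serve, for instance the one with
$\sigma=11/12$ in \cite{OAI2}.
\end{rem}

\section{Character sum estimates}\label{sec:sums}

In this section and the next we suppose that
\begin{equation}\label{eq:q}
q=8r\text{ with $r$ odd and squarefree},\qquad z=q^{1/13},\qquad
0<\eps<\tfrac1{100}.
\end{equation}
Implied constants may depend on $\eps$, and $q$ is large in terms of
$\eps$. We recall the theorems of Burgess and Weil in the form in
which they are used.

\begin{lem}[{\cite{Bur2}, \cite[Theorem 12.6]{IK}}]\label{lem:burgess}
Let $\chi$ be a primitive character to a squarefree modulus $m>1$. For
all integers $\nu\geq2$ and all $\eps'>0$, $M\in\R$ and $Y\geq1$,
\[\sum_{M<n\leq M+Y}\chi(n)\ll_{\nu,\eps'}
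Y^{1-\frac1\nu}m^{\frac{\nu+1}{4\nu^2}+\eps'}.\]
\end{lem}

\begin{lem}[{\cite[Theorem 11.23]{IK}}]\label{lem:weil}
Let $p$ be an odd prime and let $P\in\mathbb F_p[X]$ be monic and not
a square. Then
$\bigl|\sum_{n\bmod p}\leg{P(n)}p\bigr|\leq(\deg P)\sqrt p$.
\end{lem}

Part (b) below is an estimate of the type of Graham and Ringrose
\cite{GR}, which rests on the $q$-analogue of van der Corput's method
\cite{HB}. We prove it because we need sums that are only slightly
longer than the largest prime factor of the conductor.

\begin{prop}\label{prop:sums}
There is $c=c(\eps)>0$ with the following property. Let $\chi$ be a
non-principal real character modulo $q$ with conductor $f$. Then
$S(x,\chi)\ll xq^{-c}$ in each of the following cases:
\begin{enumerate}
\item[(a)] $x\geq f^{1/4}q^\eps$;
\item[(b)] $x\geq zq^\eps$, and no prime factor of $f$ exceeds $z$.
\end{enumerate}
\end{prop}

\begin{proof}
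In \eqref{eq:mob} the terms with $e>q^{\eps/2}$ contribute at most
$\tau(q)xq^{-\eps/2}$. In the other terms $x/e$ satisfies the
hypothesis with $\eps/2$ in place of $\eps$. It is therefore enough to
prove the assertion, for every $\eps$, for a primitive real character
$\chi$ of conductor $f\mid q$, $f>1$. Since $|S(x,\chi)|\leq f$, we
may also assume that $f>xq^{-\eps/2}$. Write $f=f'f''$ with $f'\mid8$
and $f''$ odd, and let $\chi=\chi'\chi''$ accordingly. Then $f''>1$,
and in case (b) even $f''>z$.

(a) We have $\chi(8m+j)=\chi'(j)\chi''(8)\chi''(m+\bar8j)$, where
$8\cdot\bar8\equiv1\pmod{f''}$. Split the sum into residue classes
modulo $8$ and apply Lemma \ref{lem:burgess} with
$\nu=\lceil1/\eps\rceil$ and $\eps'=\eps/(4\nu)$. This gives
\[S(x,\chi)\ll x\bigl(f^{1/4}q^{\eps/2}/x\bigr)^{1/\nu}
\leq xq^{-\eps/(2\nu)}.\]

(b) Start from the prime factorization of $f''$, and multiply two
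factors together whenever both are at most $\sqrt z$. In the end all
factors are at most $z$, and all but at most one exceed
$\sqrt z=q^{1/26}$. There are at least two of them, as $f''>z$.
Adjoining $f'$, we obtain pairwise coprime integers $f_i\leq z$ with
\[f=f_0f_1\cdots f_k,\qquad1\leq k\leq26,\qquad
f_0>\sqrt z\text{ odd}.\]
Let $\chi=\psi_0\psi_1\cdots\psi_k$ be the corresponding
factorization. Then $\psi_0$ is the Jacobi symbol modulo $f_0$. Put
$H=\lfloor q^{\eps/30}\rfloor$, so that
\[zH/x\leq1/H\qquad\text{and}\qquad H^k\leq z^{1/4}.\]
We write $\E_n$ for the average over the integers $1\leq n\leq x$.
Variables named $h$ are averaged over $\{1,\dots,H\}$.

Let $A,B\colon\Z\to[-1,1]$, where $B$ has period $m\leq z$. Shifting
$n$ by $mh$ gives
\[\E_nA(n)B(n)=\E_nB(n)\E_hA(n+mh)+O(1/H),\]
and Cauchy's inequality yields
\begin{equation}\label{eq:vdC}
|\E_nA(n)B(n)|^2\ll\E_{h,h'}|\E_nA(n+mh)A(n+mh')|+1/H.
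\end{equation}
For $\mathbf h=(h_{l,0},h_{l,1})_{1\leq l\leq k}$ and $0\leq i\leq k$
define
\[P_i(X)=\prod_{\sigma\in\{0,1\}^i}
\Bigl(X+\sum_{l=1}^if_lh_{l,\sigma_l}\Bigr),\qquad
T_i=\E_{\mathbf h}\bigl|\E_n(\psi_0\psi_{i+1}\cdots\psi_k)(P_i(n))\bigr|.\]
Thus $P_0(X)=X$ and $T_0=|\E_n\chi(n)|$. For $1\leq i\leq k$ apply
Cauchy's inequality in $\mathbf h$, and then \eqref{eq:vdC} with
$m=f_i$, $B=\psi_i\circ P_{i-1}$ and
$A=(\psi_0\psi_{i+1}\cdots\psi_k)\circ P_{i-1}$. We get
$T_{i-1}^2\ll T_i+1/H$, and hence
\begin{equation}\label{eq:iter}
T_0^{2^k}\ll T_k+1/H.
\end{equation}

It remains to bound $T_k$. Put $\Delta=\prod_l(h_{l,0}-h_{l,1})$. The
proportion of $\mathbf h$ with $\Delta=0$ is at most $k/H$. Suppose
that $\Delta\neq0$, and let $p\mid f_0$ be a prime not dividing
$\Delta$. We claim that $P_k$ is not a square modulo $p$. Otherwise
all its roots modulo $p$ have even multiplicity. With
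$\zeta=e^{2\pi i/p}$, the number
\[\sum_{\sigma\in\{0,1\}^k}\zeta^{\sum_lf_lh_{l,\sigma_l}}
=\prod_{l=1}^k\bigl(\zeta^{f_lh_{l,0}}+\zeta^{f_lh_{l,1}}\bigr)\]
then lies in $2\Z[\zeta]$. But each factor on the right is a root of
unity times $1+\zeta^j=(1-\zeta^{2j})/(1-\zeta^j)$ with $p\nmid j$,
and this is a unit of $\Z[\zeta]$ because $p$ is odd. The claim
follows.

By periodicity, the Chinese remainder theorem and Lemma
\ref{lem:weil},
\[|\E_n\psi_0(P_k(n))|\ll
2^{k\omega(f_0)}\Bigl(\frac{(f_0,\Delta)}{f_0}\Bigr)^{1/2}+\frac{f_0}x
\ll q^{o(1)}z^{-1/8}+\frac1H\ll\frac1H,\]
where we used $|\Delta|\leq H^k\leq z^{1/4}$. So $T_k\ll1/H$, and
\eqref{eq:iter} completes the proof.
\end{proof}

\section{The classical case}\label{sec:classical}

We now prove Theorems \ref{thm:classes} and \ref{thm:classical}. It is
enough to consider moduli of the form \eqref{eq:q}. Indeed, let
$m\in\N$ and let $r$ be the product of its odd prime divisors. Every
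square class modulo $m$ contains an odd integer, and a unit that is a
square modulo $8r$ is a square modulo $m$. Hence $D(m)\leq D(8r)$,
while $8r\leq8m$.

Write $q=q_1q_2$, where $q_2$ is the product of the prime factors of
$q$ that exceed $z$, and put $w=zq^\eps$. If $q_2=1$, then
\eqref{eq:orth}, \eqref{eq:Phi} and Proposition \ref{prop:sums}(b)
give $D(q)\leq w$. From now on let $q_2>1$. For $(n,q)=1$ define
\[\pi(n)=\Bigl([n]_{q_1},\leg n{q_2}\Bigr)\in
\Gamma:=G(q_1)\times\{\pm1\}.\]
This induces a homomorphism from $G(q)$ onto $\Gamma$.

The plan is as follows. A real character that does not factor through
$\Gamma$ omits a large prime from its conductor, so Burgess's bound
applies to it at length $w^3$. (A similar isolation of the Jacobi
symbol occurs in \cite{HVZ}.) The first factor of $\Gamma$ is already
covered at length $w$. This leaves one sign, which we control by
taking products.

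Put $\rho=\varphi(q)/q$ and
\[L=(\log q)\max_{n\leq q}\tau(n)=q^{o(1)}.\]
For large $q$ we have $|\Gamma|\leq|G(q)|\leq L$ and
$\tau(q)/\rho\leq L$.

\begin{defi}
Let $1\leq x\leq q$. An element $\gamma\in\Gamma$ is $C$-frequent at
$x$ if at least $xL^{-C}$ positive integers $n\leq x$ satisfy
$(n,q)=1$ and $\pi(n)=\gamma$. We simply say frequent when $C$ is
bounded by an absolute constant.
\end{defi}

Each part of the next lemma is applied a bounded number of times, so
the constants $C$ remain bounded.

\begin{lem}\label{lem:freq}
Let $x,x'\geq1$ and $xx'\leq q$.
\begin{enumerate}
\item If $\gamma$ is $C$-frequent at $x$ and $\gamma'$ is
$C'$-frequent at $x'$, then $\gamma\gamma'$ is $(C+C'+1)$-frequent at
$xx'$.
\item The identity is $7$-frequent at $x$.
\item If $\gamma$ is $C$-frequent at $x$, then it is $(C+8)$-frequent
at $xx'$.
\end{enumerate}
\end{lem}

\begin{proof}
An integer up to $q$ is a product of two positive integers in at most
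$L$ ways, which gives (1). For $t\geq1$, \eqref{eq:Phi} implies
\[\Phi_q(t)\geq\max(1,\rho t-\tau(q))\geq\frac{\rho t}{2\tau(q)}
\geq tL^{-2}.\]
So some $\gamma$ is $3$-frequent at $\sqrt x$. Its square is the
identity, and (2) follows from (1). Assertion (3) follows from (1)
and (2).
\end{proof}

Next we need a counting form of Vinogradov's device. Some care is
required because $\rho$ may be small.

\begin{lem}\label{lem:vino}
For every non-trivial character $\psi$ of $\Gamma$ there is an element
$\gamma$ with $\psi(\gamma)=-1$ that is frequent at $z^2$.
\end{lem}

\begin{proof}
Let $\chi$ be the non-principal real character modulo $q$ given by
$\psi\circ\pi$. Put $X=q^{0.251}$ and $y=z^2=q^{2/13}$. By
\eqref{eq:Phi} and Proposition \ref{prop:sums}(a), used with $1/1000$
in place of $\eps$, there are $(\frac12+o(1))\rho X$ integers
$1\leq n\leq X$ with $\chi(n)=-1$. Each of them is coprime to $q$ and
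has a prime factor $p$ with $\chi(p)=-1$. Therefore
\begin{equation}\label{eq:vino}
\Bigl(\frac12+o(1)\Bigr)\rho X\leq
X\sum_{\substack{p\leq y\\\chi(p)=-1}}\frac1p+\sum_{y<p\leq X}\Phi_q(X/p).
\end{equation}

To estimate the last sum, let $\ell=\log q/\log\log q$ and let $q_0$
be the product of the primes $p\leq\ell$ that divide $q$. By Mertens'
theorem
\[\sum_{p\mid q,\ p>\ell}\frac1p\leq\sum_{\ell<p\leq\log q}\frac1p
+\frac{\omega(q)}{\log q}=o(1),\]
so $\varphi(q_0)/q_0=(1+o(1))\rho$. Put $V=2^{\omega(q_0)}\log q$.
Since $\rho\gg1/\log\log q$, it follows from \eqref{eq:Phi} that
\[\Phi_q(t)\leq\Phi_{q_0}(t)\leq(1+o(1))\rho t\qquad
\text{uniformly for }t\geq V.\]
Chebyshev's bound for the number of primes up to $\ell$ gives
$\log V\ll\log q/(\log\log q)^2$, and so $\log V/\log q=o(\rho)$. We
use the trivial bound $\Phi_q(t)\leq t$ for $t<V$. Then Mertens'
theorem yields
\begin{align*}
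\sum_{y<p\leq X}\Phi_q(X/p)
&\leq(1+o(1))\rho X\sum_{y<p\leq X}\frac1p+X\sum_{X/V<p\leq X}\frac1p\\
&=\Bigl(\log\frac{\log X}{\log y}+o(1)\Bigr)\rho X.
\end{align*}
Here $\log X/\log y=1.6315$, whose logarithm is less than $0.49$. Thus
\eqref{eq:vino} gives
\[\sum_{p\leq y,\ \chi(p)=-1}\frac1p\gg\rho.\]
By dyadic subdivision there is $2\leq t\leq y$ such that
$\gg\rho t/\log q$ primes $p\in(t/2,t]$ have $\chi(p)=-1$. Since
$|\Gamma|\leq L$, some $\gamma$ with $\psi(\gamma)=-1$ is frequent at
$t$. By Lemma \ref{lem:freq}(3) it is frequent at $y$.
\end{proof}

\begin{prop}\label{prop:all}
Every element of $\Gamma$ is frequent at $w^3$.
\end{prop}

\begin{proof}
Note that $w^3\leq q$. Regard the characters of $G(q_1)$ as characters
modulo $q$. By orthogonality and Proposition \ref{prop:sums}(b), for
every $g\in G(q_1)$,
\[\#\{1\leq n\leq w\colon(n,q)=1,\ [n]_{q_1}=g\}
=\frac{\Phi_q(w)}{|G(q_1)|}+O(wq^{-c})\geq wL^{-4}.\]
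So we can choose a sign $s(g)$ such that $(g,s(g))$ is frequent at
$w$. By Lemma \ref{lem:freq}(2) we may take $s(1)=1$.

Fix $g\in G(q_1)$. The element $(g,s(g))$ is frequent at $w^3$ by
Lemma \ref{lem:freq}(3). For $(g,-s(g))$ we distinguish two cases.

\emph{Case 1: there are $h,h'\in G(q_1)$ with
$s(h)s(h')s(ghh')=-s(g)$.} As $G(q_1)$ has exponent $2$, we have
\[(g,-s(g))=(h,s(h))\cdot(h',s(h'))\cdot(ghh',s(ghh')).\]
This is frequent at $w^3$ by Lemma \ref{lem:freq}(1).

\emph{Case 2: $s(h)s(h')s(ghh')=s(g)$ for all $h,h'\in G(q_1)$.}
Taking $h'=1$, we find that $s(gh)=s(g)s(h)$ for all $h$. Hence
$s(ghh')=s(g)s(hh')$, and the hypothesis becomes $s(hh')=s(h)s(h')$.
Thus $s$ is a homomorphism, and $\psi(h,\sigma)=\sigma s(h)$ is a
non-trivial character of $\Gamma$. By Lemma \ref{lem:vino} some
element $(h,-s(h))$ is frequent at $z^2$. It follows that
\[(g,-s(g))=(h,-s(h))\cdot(gh,s(gh))\]
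is frequent at $z^2w$, and therefore at $w^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
Let $(a,q)=1$ and apply \eqref{eq:orth} with $x=w^3=z^3q^{3\eps}$. On
the integers coprime to $q$, each real character modulo $q$ has a
unique representation
\[\chi(n)=\chi_1(n)\leg ne,\]
where $\chi_1$ is a real character modulo $q_1$ and $e\mid q_2$. The
characters with $e\in\{1,q_2\}$ are exactly those that factor through
$\pi$. By orthogonality on $\Gamma$ and Proposition \ref{prop:all},
their contribution to \eqref{eq:orth} is
\[\frac{|\Gamma|}{|G(q)|}\,
\#\{1\leq n\leq x\colon(n,q)=1,\ \pi(n)=\pi(a)\}\geq xq^{-o(1)}.\]
If $1<e<q_2$, then $\chi$ is non-principal. Since $q_2/e>z$, its
conductor satisfies $f\leq q_1e<q/z=z^{12}$. Hence
$x\geq f^{1/4}q^\eps$, and by Proposition \ref{prop:sums}(a) all these
characters together contribute $O(xq^{-c})$. So the count in
\eqref{eq:orth} is positive, and $D(q)\leq q^{3/13+3\eps}$ for all
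large $q$ of the form \eqref{eq:q}. As $\eps$ may be taken arbitrarily
small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
By Theorem \ref{thm:classes}, Proposition \ref{prop:transfer} applies
with every $\kappa\in(\frac3{13},1]$. It remains to note that
$2/(3+\frac6{13})=\frac{26}{45}$.
\end{proof}

\section{The case of two-dimensional progressions}\label{sec:prog}

Corollary \ref{cor:prog} follows on inserting Theorems \ref{thm:main}
and \ref{thm:classical} into the next statement. For comparison,
Theorem \ref{thm:Z} would give the exponent $5/7$ in this way.

\begin{prop}
Let $0<\eta\leq1$ and suppose that $\M(N)\leq BN^{-\eta}$ for all real
$N\geq1$. If $T\geq1$ and the progression $\mathcal P\subset[-T,T]$ in
\eqref{eq:P} contains no non-zero square, then
$|\mathcal P|\ll_BT^{1-\eta/2}$.
\end{prop}

\begin{proof}
We may assume that $X_1,X_2$ are non-negative integers with
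$q_1X_1\leq q_2X_2$, and that $X_2\geq1$. Put $Y=q_2X_2\leq T$ and
$g=(q_1,q_2)$. Write $q_i=gr_i$, and let $N=\sqrt{Y/2}/g$. If $N<1$,
then
\[|\mathcal P|\leq4Y/g+1\ll\sqrt T,\]
which suffices.

Let $N\geq1$ and choose $\bar r_1$ with $r_1\bar r_1\equiv1\pmod{r_2}$.
The hypothesis for $\xi=g\bar r_1/r_2$ gives integers $1\leq m\leq N$
and $x_1$ with
\[x_1\equiv g\bar r_1m^2\pmod{r_2},\qquad|x_1|\leq Br_2N^{-\eta}.\]
Then $gm^2=x_1r_1+x_2r_2$ for some $x_2\in\Z$, that is,
$(gm)^2=x_1q_1+x_2q_2$. If $|x_1|\leq X_1/2$, then
$|x_2|q_2\leq(gm)^2+q_1X_1/2\leq Y$, and the square $(gm)^2$ belongs
to $\mathcal P$. This is excluded, so $|x_1|>X_1/2$ and hence
$2X_1+1\leq5|x_1|$. We conclude that
\[|\mathcal P|\leq(2X_1+1)(2X_2+1)\leq15B\,\frac Yg\,N^{-\eta}
\ll_BY^{1-\eta/2}g^{\eta-1}\leq T^{1-\eta/2}.\qedhere\]
\end{proof}

\section*{Final remarks}

We have not proved the conjectured bound $\M(N)\ll_\eps N^{-1+\eps}$,
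and Lemma \ref{lem:linear} cannot yield it. The conditions
\eqref{eq:box} imply $\delta^3N^2\geq q\|q\xi\|$. For badly
approximable $\xi$ they therefore force $\delta\gg_\xi N^{-2/3}$,
however small $D(q)$ may be. So Theorem \ref{thm:main} reaches the
limit of this lemma up to a factor $N^{o(1)}$. Any larger uniform
exponent would also improve the second part of Theorem \ref{thm:Z}.

\end{document}
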